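# Golden mean Siegel disks with non-locally connected boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Siegel disk of a quadratic complex Hénon map need not be bounded by a Jordan curve, even when its rotation number is the golden mean. For a dense set of volume-preserving maps in the golden-mean Hénon family, the boundary of the Siegel disk is not locally connected. These disks are properly embedded in Siegel balls, whose linearizing maps therefore have no continuous extension to the boundary. For another dense set of parameters, the Siegel disk accumulates on each of its own points. The results hold for every algebraic irrational rotation number and for almost every rotation number.

**Contents**

1. Introduction
2. Linearizing maps and definition of the Siegel disk
3. Perturbation of the linearizing map
4. Fjords
5. Boundary of the Siegel disk
6. A proof of the perturbation theorems

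## 1. Introduction

Let $\theta=(\sqrt5-1)/2$ and $\lambda=e^{2\pi i\theta}$. The quadratic Hénon maps with a fixed point of multiplier $\lambda$ form the family
$$H_\mu(X,Y)=\big(X^2+(\lambda+\mu)X-\lambda\mu Y,\;X\big),$$
where $\mu$ is the second multiplier at the origin. For $|\mu|<1$, and for almost every $\mu$ on the unit circle, the origin is the center of an invariant holomorphic disk on which $H_\mu$ is conjugate to the rotation by $\theta$. The maximal such disk is the Siegel disk of $H_\mu$. For $\mu=0$ it is a copy of the Siegel disk of the polynomial $X^2+\lambda X$.

In the early 1980s Douady and Sullivan conjectured that every Siegel disk of a rational map is bounded by a Jordan curve. For quadratic polynomials with a rotation number of bounded type this follows from the work of Douady, Ghys, Herman and Świątek (see [Do]). Petersen and Zakeri [PZ] proved it for quadratic polynomials with almost every rotation number, and Zhang [Zh] for all rational maps in the bounded type case. For recent work on the quadratic case see [P1]. Chéritat [Ch] constructed relatively compact Siegel disks with non-locally connected boundary. His maps come from Runge approximation, and their rotation numbers are not Diophantine.

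Much less is known in two variables. Gaidashev, Radu and Yampolsky [GRY] proved that the golden-mean Siegel disk of $H_\mu$ is bounded by a Jordan curve when $|\mu|$ is small. Yampolsky and Yang [YY] showed that this curve is not smooth. These results rest on one-dimensional renormalization, and do not reach the volume-preserving maps $|\mu|=1$. Tangerman [Ta] has recently asked, in the related setting of complexified area-preserving maps, whether such boundaries are topological circles. A bounded Fatou component with non-locally connected boundary was found in [P2] for a non-invertible polynomial map of $\mathbb C^2$.

We prove that the analogue of the Douady–Sullivan conjecture for Hénon maps is false, and that it fails in the family studied in [GRY]. For a dense set of $\mu$ on the unit circle, the golden-mean Siegel disk of $H_\mu$ has a non-locally connected boundary. Our method says nothing about typical $\mu$, and the question remains open for general $|\mu|<1$.

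We move $\mu$ repeatedly to the vicinity of a resonance. This is a version of the Anosov–Katok method [AK] inside a fixed polynomial family, of the kind Avila, Buff and Chéritat [ABC] used to produce smooth Siegel disks. The description of a nearly resonant map by a model vector field is also familiar; see Buff and Chéritat [BC] and, for Hénon maps, Krikorian [Kr].

The main new step is to identify the model at a resonance $\lambda^k\mu^l=1$ of high order. Very little is known about the resonant terms, but preservation of volume and an argument of Wiman–Valiron type (cf. [Ha]) determine their effect. The perturbed linearizing map spreads a single invariant torus over a whole segment of the old tori. By iterating this step we cut fjords of a prescribed depth into the Siegel disk, at an arbitrarily small cost in conformal radius.

### Structure of the paper

In §2 we define the linearizing maps and state the main results, Theorems 2.3 and 2.4. In §3 we formulate two perturbation theorems, whose proofs contain all of the small divisor estimates and are deferred to §6. In §4 we use them to construct fjords, and in §5 we prove the main results.

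## 2. Linearizing maps and definition of the Siegel disk

Let $\mathbb T$ be the unit circle and $\mathbb D_r=\{|z|<r\}$. We write $x=(z,w)\in\mathbb C^2$ and use the maximum norm. Products and exponentials of vectors are taken coordinatewise. For $a\in\mathbb Z^2$ put $x^a=z^{a_1}w^{a_2}$ and $|a|=|a_1|+|a_2|$. The standard basis is $e_1,e_2$, and $\mathbf 1=(1,1)$.

**Definition 2.1.** A real number $\theta$ is *admissible* if it is Diophantine and $\lambda=e^{2\pi i\theta}$ satisfies, for some $C$,
$$|P(\lambda)|\ge \exp\big(-(2+\deg P+\log\|P\|)^C\big)\quad\text{for all nonzero }P\in\mathbb Z[t].\tag{2.1}$$
Here $\|P\|$ is the sum of the absolute values of the coefficients.

Every real algebraic irrational is admissible. Indeed, $\lambda=(-1)^{2\theta}$, and (2.1) is Gel'fond's transcendence measure for algebraic powers of algebraic numbers (see [Wa]).

Almost every $\theta$ is admissible as well. There are at most $e^{CT^2}$ polynomials with $\deg P+\log\|P\|\le T$. By the Borel–Cantelli lemma, almost every $\lambda\in\mathbb T$ is at distance at least $e^{-T^3}$ from all of their roots for large $T$, and (2.1) follows.

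We fix an admissible $\theta$. For $\mu\in\mathbb T$ set $\Lambda=(\lambda,\mu)$, and let $E_\mu$ be the matrix with columns $(\lambda,1)$ and $(\mu,1)$. We call $\mu$ *non-resonant* if $\Lambda^a\ne1$ for all $a\ne0$. In this case there is a unique formal series $\Phi_\mu$ with
$$H_\mu\circ\Phi_\mu(x)=\Phi_\mu(\Lambda x),\qquad \Phi_\mu(0)=0,\qquad D\Phi_\mu(0)=E_\mu .$$
It has the form $\Phi_\mu(x)=(\chi(\Lambda x),\chi(x))$, where $\chi=z+w+\sum_{|a|\ge2}\chi_ax^a$ and
$$D_a\chi_a=c_a,\qquad D_a=\frac{(\Lambda^a-\lambda)(\Lambda^a-\mu)}{\Lambda^a},\qquad c_a=\sum_{a'+a''=a}\chi_{a'}\chi_{a''}.\tag{2.2}$$

Let $\mathcal D$ be the set of $\mu\in\mathbb T$ such that $|\Lambda^a-1|\ge\gamma|a|^{-\tau}$ for some $\gamma,\tau>0$ and all $a\neq0$. It has full measure. By Siegel's theorem (see Lemma 6.2), $\Phi_\mu$ converges near $0$ for $\mu\in\mathcal D$.

Whenever $\Phi_\mu$ converges near $0$, its domain of convergence $\mathcal R_\mu$ is a logarithmically convex complete Reinhardt domain. For $s\in\mathbb R^2$ and $S\subset\mathbb R^2$ we put
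$$P_s=\{|z|\le e^{s_1},\ |w|\le e^{s_2}\},\qquad P_S=\bigcup_{s\in S}P_s,\qquad U(\mu)=\{s:P_s\subset\mathcal R_\mu\}.$$
The set $U(\mu)$ is open and convex.

**Lemma 2.2.** *The map $\Phi_\mu$ is injective on $\mathcal R_\mu$ and has constant nonzero Jacobian.*

*Proof.* The Jacobian is invariant under $\Lambda$, whose powers are dense in $\mathbb T^2$. Hence it is constant. If $\Phi_\mu(x)=\Phi_\mu(x')$, then $\Phi_\mu(tx)=\Phi_\mu(tx')$ for all $t\in\mathbb T^2$, and so for all $t$ in the unit bidisk. Taking $t$ small gives $x=x'$. ∎

The domain $\Omega_\mu=\Phi_\mu(\mathcal R_\mu)$ is the *Siegel ball* of $H_\mu$. Put $\varphi_\mu(z)=\Phi_\mu(z,0)$. If this series has radius of convergence $R>0$, the *Siegel disk* is $\Delta_\mu=\varphi_\mu(\mathbb D_R)$. Its *boundary* $\partial\Delta_\mu$ is the set of limit points of $\varphi_\mu(z)$ as $|z|\to R$. All of these sets are bounded, since the points with bounded full orbit under a Hénon map form a compact set.

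### 2.1. Statement of results

**Theorem 2.3.** *Let $\theta$ be admissible, for instance $\theta=(\sqrt5-1)/2$. There is a dense set of non-resonant $\mu\in\mathbb T$ for which the following holds:*

(i) *$H_\mu$ is linearizable at the origin;*

(ii) *the Siegel disk $\Delta_\mu$ is a closed complex submanifold of the Siegel ball $\Omega_\mu$, and $\partial\Delta_\mu=\overline{\Delta}_\mu\setminus\Delta_\mu$;*

(iii) *$\partial\Delta_\mu$ is not locally connected.*

*In particular, $\partial\Delta_\mu$ is not a Jordan curve, and neither $\varphi_\mu$ nor $\Phi_\mu$ extends continuously to the closure of its domain.*

**Theorem 2.4.** *Let $\theta$ be admissible. There is a dense set of non-resonant $\mu\in\mathbb T$ for which $H_\mu$ has a Siegel disk with $\partial\Delta_\mu=\overline\Delta_\mu$. In particular, $\varphi_\mu$ is not an embedding, and $\partial\Delta_\mu$ contains the fixed point.*

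## 3. Perturbation of the linearizing map

Let $\mu_0,\mu\in\mathcal D$, and let $Q\subset U(\mu_0)$ be finite. We say that $\mu$ is *$(\varepsilon,Q)$-close* to $\mu_0$ if
$$|\mu-\mu_0|<\varepsilon,\qquad Q\subset U(\mu),\qquad |\Phi_\mu-\Phi_{\mu_0}|<\varepsilon\ \text{ on }P_Q .$$

The first perturbation takes place near a resonance $\mu=\lambda^m$. It winds an invariant circle of the Siegel disk around an invariant torus.

**Theorem 3.1.** *Let $\mu_0\in\mathcal D$ and $r,\rho,\rho'>0$, and suppose that $\{|z|\le r,\ |w|\le\rho+\rho'\}\subset\mathcal R_{\mu_0}$. Let $Q$ be a finite subset of $U(\mu_0)\cap\{s_1<\log r\}$, and let $\varepsilon>0$. For arbitrarily large $m$ there exist $\mu\in\mathcal D$ and $w_0$ with $|w_0|=\rho$ such that:*

(i) *$\mu$ is $(\varepsilon,Q)$-close to $\mu_0$;*

(ii) *the bidisk $\{|z|\le r,\ |w|\le\rho'\}$ lies in $\mathcal R_\mu$, and on it*
$$\big|\Phi_\mu(z,w)-\Phi_{\mu_0}\big(z,\,w+w_0(z/r)^m\big)\big|<\varepsilon .$$

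The second takes place near a resonance $\lambda^k\mu^l=1$ with $k>l>0$. It produces a torus, located at an intermediate point of a segment $[s^0,s^1]$, whose image reaches the old torus at the end $s^1$.

**Theorem 3.2.** *Let $\mu_0\in\mathcal D$ and $s^0,s^1\in U(\mu_0)$. Suppose that $v=s^1-s^0$ satisfies $v_1<0$ and $\omega:=v_1+v_2>0$, and put*
$$\alpha=\frac1\omega\log\frac{1+e^\omega}2\in(0,1).$$
*Let $Q\subset U(\mu_0)$ be a finite set lying on or below the line $s^0+\mathbb Rv$. For every $\varepsilon>0$ there exist $\mu\in\mathcal D$ and $s\in U(\mu)$ with $|s-s^0-\alpha v|<\varepsilon$ such that:*

(i) *$\mu$ is $(\varepsilon,Q)$-close to $\mu_0$;*

(ii) *for every $(z,w)\in P_{[s^0,s]}$ there is $(z',w')\in P_{[s^0,s^1]}$ with*
$$|z'|>|z|\,e^{s^1_1-s_1}-\varepsilon,\qquad |\Phi_\mu(z,w)-\Phi_{\mu_0}(z',w')|<\varepsilon;$$

(iii) *for every $\vartheta\in\mathbb T^2$ there is $\vartheta'\in\mathbb T^2$ with*
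$$|\vartheta'-\vartheta|<\varepsilon,\qquad|\Phi_\mu(\vartheta'e^s)-\Phi_{\mu_0}(\vartheta e^{s^1})|<\varepsilon.$$

We always include $s^0$ in $Q$, so that $[s^0,s]\subset U(\mu)$.

## 4. Fjords

By repeating Theorem 3.2 we can place the new torus next to $s^0$, while its image still reaches $s^1$.

**Lemma 4.1.** *Suppose that the points of $Q$ other than $s^0$ lie strictly below the line $s^0+\mathbb Rv$. Then Theorem 3.2 remains true with the condition on $s$ replaced by $|s-s^0|<\varepsilon$ and $s_1<s^0_1$.*

*Proof.* Apply Theorem 3.2 repeatedly, keeping $s^0$ and $Q$, and taking the output $(\mu,s)$ as the next $(\mu_0,s^1)$. Note that $e^{\alpha\omega}-1=(e^\omega-1)/2$. We may therefore choose the successive errors, with sum less than $\varepsilon$, so small that:

- the direction of $v$ stays as close as we wish to the original one;
- the first coordinate of $s$ increases and stays below $s_1^0$;
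- $e^\omega-1$ is multiplied by at most $2/3$ at each step.

Then the hypotheses persist, and $s\to s^0$. Properties (i)–(iii) pass to the composition of two steps, with the errors adding. For (ii) this uses $e^{s^1_1-s_1}\le1$. We stop after finitely many steps. ∎

**Proposition 4.2.** *Let $\mu_0\in\mathcal D$, $r>0$ and $d>0$, and suppose that $\overline{\mathbb D}_r\times\{0\}\subset\mathcal R_{\mu_0}$. Let $Q$ be a finite subset of $U(\mu_0)\cap\{s_1<\log r-d\}$. For every $\varepsilon>0$ there exist $\mu\in\mathcal D$, $r'\in(r,r+\varepsilon)$ and $\rho>0$ such that the map $W=\Phi_{\mu_0}^{-1}\circ\Phi_\mu$ is defined near $\{|z|\le r',\ |w|\le\rho\}$, and:*

(i) *$\mu$ is $(\varepsilon,Q)$-close to $\mu_0$;*

(ii) *on this bidisk, $|z|e^{-d}-\varepsilon<|W_1|<r+\varepsilon$, $|W_2|<\varepsilon$ and $|W_1(z,0)-z|<\varepsilon$;*

(iii) *for every $\zeta$ with $|\zeta|=r$ there is $(z,w)$ with $|z|=r'$, $|w|=\rho$, $|z-\zeta|<\varepsilon$ and $|W_1(z,w)-\zeta e^{-d}|<\varepsilon$;*

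(iv) *for every $z$ with $|z|=r'$ there is a simple polygonal arc from $0$ to the circle $|w|=\rho$ on which $|W_1(z,w)-z|<\varepsilon$.*

*Proof.* Take $\varepsilon'\ll\varepsilon$. Choose $r''>r$ and $\rho_0>0$ with $r''-r$ and $\rho_0$ much smaller than $\varepsilon'$, and with $\{|z|\le r'',\ |w|\le\rho_0\}\subset\mathcal R_{\mu_0}$. Set
$$s^1=(\log r-d,\ \log\rho_0),\qquad s^0=(\log r'',\ \log\rho_0-M).$$
For large $M$ we have $\omega>0$, and $Q$ lies strictly below the line through these points. Apply Lemma 4.1 to $Q\cup\{s^0\}$ with a very small error, and put $(r',\rho)=e^s$. Then $r<r'<r''$.

By Lemma 2.2, $\Phi_{\mu_0}^{-1}$ is holomorphic near the compact set $\Phi_{\mu_0}(P_{[s^0,s^1]})$. So $W$ is defined, and (i)–(iii) hold with $\varepsilon'$ in place of $\varepsilon$. The estimate on $W_1(z,0)$ comes from the inclusion $\overline{\mathbb D}_{r'}\times\{0\}\subset P_{s^0}$.

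For (iv), consider the harmonic function $h(w)=\operatorname{Re}(\bar zW_1(z,w))$. By the maximum principle, the component of $\{h>h(0)-\varepsilon'\}$ containing $0$ reaches the circle $|w|=\rho$. On this component
$$|W_1-z|^2=|W_1|^2+r'^2-2h=O(\varepsilon').\qquad∎$$

## 5. Boundary of the Siegel disk

### 5.1. The inductive construction

Fix $\mu_0\in\mathcal D$. We construct $\mu_j\in\mathcal D$, positive numbers $r_j<r_j^+$, $d_j$, $\rho_j$, $\varepsilon_j$, and finite sets $Q_j\subset U(\mu_j)\cap\{s_1<\log r_j-d_j\}$. Write $\Phi_j=\Phi_{\mu_j}$, $\varphi_j=\varphi_{\mu_j}$, and
$$\Sigma_j=\{r_je^{-2d_j}<|z|<r_j^+,\ |w|<\rho_j\},\qquad V_j=\Phi_j(\Sigma_j),\qquad\gamma_j=\varphi_j(\partial\mathbb D_{r_j}).$$
Let $B(p,c)$ denote the closed ball of radius $c$ about $p$. For a fixed $c>0$ we require the following, where (c)–(f) concern $j\ge1$.

(a) $\overline\Sigma_j\subset\mathcal R_{\mu_j}$.

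(b) $|\varphi_j(\zeta_j)-\varphi_j(\zeta_je^{-d_j})|>3c$ for some $\zeta_j$ with $|\zeta_j|=r_j$.

(c) $\mu_j$ is $(\varepsilon_{j-1},Q_{j-1})$-close to $\mu_{j-1}$, $\ r_{j-1}<r_j<r_{j-1}+\varepsilon_{j-1}$, and $|\varphi_j-\varphi_{j-1}|<\varepsilon_{j-1}$ on $\overline{\mathbb D}_{r_{j-1}}$.

(d) Both $\overline V_j$ and $\varphi_j(\{r_{j-1}\le|z|\le r_j\})$ lie in $V_{j-1}$.

(e) Every point of $\gamma_{j-1}$ is within $\varepsilon_{j-1}$ of $\gamma_j$.

(f) There are $p_j\in\mathbb C^2$ and $j$ *marked points* of $\gamma_j\setminus B(p_j,2c)$ which lie in distinct components of $V_j\setminus B(p_j,c)$.

To begin, choose small $r_0,r_0^+,\rho_0$ satisfying (a). Put $d_0=1$ and $Q_0=\emptyset$, and choose $c$ so that (b) holds. The number $\varepsilon_0>0$ is arbitrary.

Suppose that stage $j-1$ is complete.

*Step 1: fjords.* Apply Proposition 4.2 to $\mu_{j-1},r_{j-1},d_{j-1},Q_{j-1}$. Denote the new linearizing map by $\Phi$, put $r_j=r'$, and let $T$ be the torus $\{|z|=r_j,\ |w|=\rho\}$. If the error is small enough, the estimates in (c) hold for $\Phi$ with $\varepsilon_{j-1}/2$, and moreover:

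- $\Phi$ maps $\{r_{j-1}\le|z|\le r_j,\ |w|\le\rho\}$ into $V_{j-1}$;
- there is $(z_*,w_*)\in T$ with $|\Phi(z_*,w_*)-p_j|>3c$, where $p_j:=\Phi(z_*,0)$;
- there is a simple polygonal arc $I$ from $0$ to the circle $|w|=\rho$, meeting this circle only at its endpoint, with $|\Phi(z_*,w)-p_j|<c$ on $I$;
- every point of $\gamma_{j-1}$ is within $\varepsilon_{j-1}/2$ of $\Phi(T)$.

The first item follows from part (ii) of the proposition, the second from part (iii) with $\zeta=\zeta_{j-1}$, and the last two from part (iv).

*Step 2: winding.* The first three items are open conditions. Choose $\rho_j$ and $d_j$ so small that they persist when $w$ is moved by $\rho_j$ and $z$ by $3d_jr_j$. We also require that $r_je^{-2d_j}>r_{j-1}$, and that $\Phi$ converges near $\{|z|\le r_j,\ |w|\le\rho+\rho_j\}$.

Apply Theorem 3.1 with $\rho'=\rho_j$, a very small error and a very large $m$. This gives $\mu_j$ such that $\Phi_j(z,w)$ is uniformly close to
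$$\Phi\big(z,\ w+\pi(z)\big),\qquad \pi(z)=w_0(z/r_j)^m .$$
Then (a), (c) and (d) hold if $r_j^+$ is close enough to $r_j$. The graph of $\pi$ over $\partial\mathbb D_{r_j}$ is $O(1/m)$-dense in $T$, which gives (e). Let $\zeta_j$ be a solution of $\pi(z)=w_*$ nearest to $z_*$. Since $|\pi(\zeta_je^{-d_j})|=\rho e^{-md_j}$ is as small as we wish, (b) holds.

*Step 3: walls.* The set $\pi^{-1}(I)$ consists of $m$ arcs from $0$ to $\partial\mathbb D_{r_j}$, each contained in an angle of size $O(1/m)$. Prolong them radially to $\partial\mathbb D_{r_j^+}$. They cut $\mathbb D_{r_j^+}$ into $m$ sectors. Since $w_*\notin I$, each sector contains exactly one solution of $\pi(z)=w_*$.

Take the $j$ solutions nearest to $z_*$ and mark their images under $\varphi_j$. These images lie outside $B(p_j,2c)$. If an arc $I'$ bounds one of the corresponding sectors, then
$$\Phi_j\big((I'\times\mathbb C)\cap\Sigma_j\big)\subset B(p_j,c),$$
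provided $r_j^+$ is close enough to $r_j$. As $\Phi_j:\Sigma_j\to V_j$ is a homeomorphism, (f) follows.

*Step 4: the next tolerance.* Obtain $Q_j$ by adding to $Q_{j-1}$ a point of $U(\mu_j)$ with first coordinate $\log r_{j-1}$. Choose $\varepsilon_j\le\varepsilon_{j-1}/2$ so small that:

- the closed $2\varepsilon_j$-balls about the marked points lie in $V_j\setminus B(p_j,2c)$;
- $\lambda^{a_1}\mu^{a_2}\neq1$ whenever $0<|a|\le j$ and $|\mu-\mu_j|\le2\varepsilon_j$.

### 5.2. Proof of Theorem 2.3

The sequence $\mu_j$ converges to a non-resonant $\mu$ with $|\mu-\mu_0|\le2\varepsilon_0$. Since $\mu_0\in\mathcal D$ and $\varepsilon_0$ were arbitrary, such limits are dense in $\mathbb T$.

Let $R=\lim r_j<\infty$. The maps $\Phi_j$ converge uniformly on each $P_{Q_i}$. Hence $H_\mu$ is linearizable and $\mathbb D_R\times\{0\}\subset\mathcal R_\mu$. Moreover,
$$|\varphi_\mu-\varphi_j|\le2\varepsilon_j\quad\text{on }\overline{\mathbb D}_{r_j}.\tag{5.1}$$

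Let $\Gamma$ be the set of limit points of $\varphi_\mu(z)$ as $|z|\to R$. By (d) and (5.1), $\Gamma\subset\overline V_{j+1}\subset V_j$ for every $j$. By (e) and (5.1), every point of $\gamma_j$ is within $2\varepsilon_j$ of $\Gamma$. Therefore $\Gamma$ contains $j$ points outside $B(p_j,2c)$ which lie in distinct components of $V_j\setminus B(p_j,c)$.

A connected subset of $\Gamma$ containing two of these points must meet $B(p_j,c)$, so its diameter exceeds $c$. Since $\Gamma$ is compact, the least distance between two of the $j$ points tends to $0$. In a locally connected compact metric space, any two sufficiently close points lie in a connected set of diameter less than $c$. Hence $\Gamma$ is not locally connected.

It follows that $\varphi_\mu$ has no continuous extension to $\overline{\mathbb D}_R$. So $R$ is its radius of convergence, $\Gamma=\partial\Delta_\mu$, and $\mathcal R_\mu\cap\{w=0\}=\mathbb D_R\times\{0\}$. By Lemma 2.2, $\Delta_\mu$ is a closed submanifold of $\Omega_\mu$ and $\Gamma\cap\Omega_\mu=\emptyset$. This proves (ii) and (iii). ∎

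### 5.3. Proof of Theorem 2.4

Let $(d_j)$ be a sequence in which every positive rational occurs infinitely often. Alternate Proposition 4.2 and Theorem 3.1 as above, with these depths and with $Q_j=\emptyset$. We keep (c), the bound $\varepsilon_j\le\varepsilon_{j-1}/2$ and the non-resonance condition of Step 4. By Proposition 4.2(iii), we can also require that every point of $\varphi_{j}(\{|z|=r_{j}e^{-d_{j}}\})$ lies within $\varepsilon_{j}$ of $\gamma_{j+1}$.

As before, $\varphi_j\to\varphi_\mu$ on $\mathbb D_R$, and (5.1) holds. The limit set $\Gamma$ now contains $\varphi_\mu(\{|z|=Re^{-d}\})$ for every rational $d>0$. Being closed, it is the closure of $\varphi_\mu(\mathbb D_R)$.

If the radius of convergence exceeded $R$, then $\varphi_\mu$ would vanish at some $z$ with $|z|=R$. It would then vanish at every $\lambda^nz$, and hence identically, which is absurd. So $\Gamma=\partial\Delta_\mu=\overline\Delta_\mu$. ∎

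## 6. A proof of the perturbation theorems

### 6.1. Elimination of non-resonant terms

Let $S\subset\mathbb R^2$ be compact. For $|t|\le1$ let $\|f\|_t$ be the supremum of $|f|$ over the interior of $P_{S+t\mathbf 1}$, where $f$ is assumed holomorphic. We write $\operatorname{ord}f$ for the order of vanishing at $0$. In this subsection constants depend only on $\tau$ and on a bound for $S$. The two lemmas below are the standard Newton scheme (cf. [Ze]).

**Lemma 6.1.** *There is $C$ with the following property. Let $\Lambda\in\mathbb T^2$, $0<\gamma\le1$ and $-1\le t-3\sigma<t\le 1$. Let $n$ and $f$ be maps of order at least $2$, and suppose that every monomial $x^ae_i$ of $f$ satisfies*
$$|\Lambda^a-\Lambda_i|\ge\gamma|a|^{-\tau}.\tag{6.1}$$
*Put $\eta=C\|f\|_t/(\gamma\sigma^{\tau+3})$ and $\nu=\|n\|_t+\|f\|_t$. If $\eta\le1/2$ and $C\nu\le\sigma$, then there are $\psi$ and $f^+$ with*
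$$(\Lambda+n+f)\circ(\mathrm{id}+\psi)=(\mathrm{id}+\psi)\circ(\Lambda+n+f^+),$$
$$\|\psi\|_{t-\sigma}\le\eta\sigma,\qquad\|f^+\|_{t-3\sigma}\le4\eta\nu,\qquad\operatorname{ord}\psi\ge\operatorname{ord}f,\qquad\operatorname{ord}f^+\ge\operatorname{ord}f+1 .$$
*Moreover, $\mathrm{id}+\psi$ maps $P_{S+(t-3\sigma)\mathbf 1}$ into $P_{S+(t-2\sigma)\mathbf 1}$.*

*Proof.* There is $c_0\in(0,1]$ such that increasing $t$ by $\sigma$ enlarges $P_{S+t\mathbf 1}$ by at least a $c_0\sigma$-neighborhood.

Solve $\psi\circ\Lambda-\Lambda\psi=f$ term by term. For a suitable $C$, Cauchy's estimates give
$$\|\psi\|_{t-\sigma}\le\gamma^{-1}\|f\|_t\sum_j(j+1)j^\tau e^{-j\sigma}\le c_0\sigma\eta .$$
Hence $\|D\psi\|_{t-2\sigma}\le\eta$. Also $\|D(n+f)\|_{t-\sigma}\le\nu/(c_0\sigma)$.

The conjugacy equation reads
$$f^+=(n+f)\circ(\mathrm{id}+\psi)-(n+f)+\psi\circ\Lambda-\psi\circ(\Lambda+n+f^+).$$
On the ball $\|f^+\|_{t-3\sigma}\le2\nu$, the right side is an $\eta$-contraction with norm at most $4\eta\nu$. It has order at least $\operatorname{ord}f+1$ whenever $\operatorname{ord}f^+\ge2$. ∎

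**Lemma 6.2.** *Suppose that (6.1) holds for all monomials of degree at least $2$, that $\operatorname{ord}f\ge2$, and that $\eta=\|f\|_t/(\gamma\sigma^{\tau+3})$ is less than a suitable constant. Then there is $\Psi$, tangent to the identity, with $(\Lambda+f)\circ\Psi=\Psi\circ\Lambda$ and $\|\Psi-\mathrm{id}\|_{t-\sigma}\le C\eta$.*

*Proof.* Iterate Lemma 6.1 with $n=0$ and $\sigma_j=2^{-j}\sigma/6$, $j\ge0$. The corresponding numbers $\eta_j$ satisfy $\eta_{j+1}\le2^{\tau+5}\eta_j^2\le\eta_j/2$. The compositions of the maps $\mathrm{id}+\psi_j$ stay within $C\eta$ of the identity, and their Taylor coefficients stabilize. ∎

### 6.2. Resonances

Fix $\mu_0\in\mathcal D$. We consider sequences of vectors $\kappa=(k,l)$, with $q=|\kappa|\to\infty$, and of points $\mu_*\in\mathbb T$ such that
$$\lambda^k\mu_*^l=1,\qquad|\mu_*-\mu_0|=O(1/q).$$
They will be of one of two types.

- *Type I:* $l=-1$ and $k\ge2$. Such sequences exist because, for any real $\beta$, there are infinitely many $k>0$ with $\operatorname{dist}(k\theta-\beta,\mathbb Z)<3/k$ [HW, Theorem 440].
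- *Type II:* $k>l>0$ are coprime, and $k/l$ tends to a prescribed limit in $(1,\infty)$. Here $\mu_*$ is an $l$-th root of $\lambda^{-k}$ nearest to $\mu_0$.

Put $\Lambda_*=(\lambda,\mu_*)$. From now on $q$ is large, and constants do not depend on $q$. A quantity is *negligible*, written $O(q^{-\infty})$, if it is $O(q^{-j})$ for every $j$.

**Lemma 6.3.** *There are $\gamma,\tau>0$ such that:*

(i) *$|\Lambda_*^a-1|\ge\gamma|a|^{-\tau}$ for all $a\notin\mathbb Z\kappa$;*

(ii) *for every $\delta\in(0,q^{-2})$ there is $\delta'\in[\delta,\delta+\delta^2]$ such that $\mu=\mu_*e^{i\delta'/l}$ satisfies $|\Lambda^a-1|\ge\gamma\delta|a|^{-\tau}$ for all $a\neq0$.*

*In (ii) we have $\mu\in\mathcal D$ and $\Lambda^\kappa=e^{i\delta'}$.*

*Proof.* (i) Let $\gamma_0,\tau_0$ be Diophantine constants of $(\lambda,\mu_0)$. If $|a|^{\tau_0+1}\le c_1q$, with $c_1$ small, then $|\Lambda_*^a-1|\ge\frac12\gamma_0|a|^{-\tau_0}$.

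Otherwise $q$ is bounded by a power of $|a|$. We then use $(\Lambda_*^a)^l=\lambda^{la_1-ka_2}$. The exponent is nonzero, so $|\Lambda_*^a-1|\ge\gamma_0q^{-1}(q|a|)^{-\tau_0}$.

(ii) Let $\gamma,\tau$ be as in (i), and put $K=\delta^{-1/(\tau+2)}$. Suppose first that $|a|\le K$. If $a\notin\mathbb Z\kappa$, the bound in (i) persists with $\gamma/2$. If $a=j\kappa\neq0$, then $|\Lambda^a-1|=|e^{ij\delta'}-1|\ge\delta/2$.

Vectors with $a_2=0$ are covered by the Diophantine condition on $\theta$. For the remaining $a$, the set of $\mu\in\mathbb T$ with $|\Lambda^a-1|<|a|^{-3\tau-8}$ has length $O(|a|^{-3\tau-8})$. The sum over $|a|>K$ is $O(\delta^3)$. This is less than the length $\delta^2/|l|$ of the arc in which $\mu$ varies. It remains to adjust $\gamma$ and $\tau$. ∎

A monomial $x^ae_i$ of degree at least $2$ is *resonant* if $a-e_i\in\mathbb Z\kappa$. In type I the only one is $z^ke_2$. In type II they are $zu^je_1$ and $wu^je_2$, where $u=x^\kappa$ and $j\ge1$. In both cases their degree is at least $q-1$.

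### 6.3. The first resonant coefficient

Let $a=(k,0)$ in type I and $a=(k+1,l)$ in type II. At $\mu=\mu_*$ the recursion (2.2) determines $\chi_{a'}$ for $|a'|<|a|$, and hence determines $c_a$.

**Lemma 6.4.** *There is an integer $A\ge2$ such that $|c_a|\ge2\exp(-q^A)$.*

*Proof.* Write $\Lambda_*=(t,t^k)$ in type I. In type II write $\Lambda_*=(t^l,t^{-k})$, which is possible since $k$ and $l$ are coprime.

By (2.2), $c_a$ is a sum over planar binary trees with $a_1$ leaves labelled $z$ and $a_2$ leaves labelled $w$. A tree contributes the product of $1/D_{a'}$ over its $|a|-2$ internal vertices other than the root, where $a'$ counts the leaves descending from the vertex. We first show that this sum is a nonzero rational function of $t$.

In type I, take $t>1$. Then $D_{(j,0)}<0$ for $2\le j<k$, so all trees contribute with the same sign.

In type II, put $\nu=la_1'-ka_2'$. For $2\le|a'|\le q$ we have $\nu\ne l,-k$, and
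$$t^kD_{a'}=t^{k+\nu}+t^{l-\nu}-t^{k+l}-1 .$$
As $t\to0^+$, this tends to $-1$ if $-k<\nu<l$, and to $\infty$ otherwise. So $(-t^{k})^{1-q}c_a$ tends to the number of trees all of whose internal non-root vertices satisfy $-k<\nu<l$.

There is at least one such tree. Join a leaf $z$ to a leaf $w$, and then attach leaves one at a time, taking $z$ if $\nu<0$ and $w$ if $\nu>0$. This keeps $\nu$ in $(-k,l)$. With $j$ leaves we have $\nu\equiv jl\pmod q$, so $\nu$ first vanishes at $j=q$, when $a'=(k,l)$. Attaching one more leaf $z$ completes the tree.

Now multiply $c_a$ by $\prod_{2\le|a'|<|a|}D_{a'}^{|a|}$. On the unit circle this factor has modulus at most $e^{Cq^3}$. The result is a nonzero Laurent polynomial $P(t)$ with integer coefficients, whose degree and $\log\|P\|$ are $O(q^5)$.

The product of $P(\iota t)$ over all $|l|$-th roots of unity $\iota$ is a nonzero Laurent polynomial in $t^{|l|}=\lambda$ with integer coefficients. Its degree and the logarithm of its norm are $O(q^6)$. Apply (2.1) to it, and bound each factor other than $P(t)$ by $\|P\|$. ∎

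### 6.4. The resonant normal form

Fix a compact set $S\subset U(\mu_0)$, and put $N=q^{A+2}$.

**Proposition 6.5.** *There are $t>0$, independent of $q$, and maps $\Theta_*,n,f_*$ such that $\Theta_*(0)=0$, $D\Theta_*(0)=E_{\mu_*}$ and*
$$H_{\mu_*}\circ\Theta_*=\Theta_*\circ(\Lambda_*+n+f_*),\tag{6.2}$$
$$\|\Theta_*-\Phi_{\mu_0}\|_t=O(1/q),\qquad\|n\|_t=O(q^{-\infty}),\qquad\|f_*\|_t\le2^{-N}.$$
*The map $n$ consists of resonant monomials. Its coefficient at $z^ke_2$ in type I, or at $zue_1$ in type II, has modulus at least $\exp(-q^A)$.*

*Proof.* We use repeated averaging, as in [Ne]. Choose $t_1\in(0,1)$ with $S+2t_1\mathbf 1\subset U(\mu_0)$. By Lemma 2.2, the map $E_{\mu_*}E_{\mu_0}^{-1}\Phi_{\mu_0}$ conjugates $H_{\mu_*}$ to $\Lambda_*+f_1$, where $\operatorname{ord}f_1\ge2$ and $\|f_1\|_{t_1}\le\epsilon/2$ with $\epsilon=O(1/q)$.

Put $\sigma_j=t_1/(12j^2)$ and $t_{j+1}=t_j-3\sigma_j$, so that $t_j>t_1/2$. Starting with $n_1=0$, we construct conjugate maps $\Lambda_*+n_j+f_j$ for $j\le N$, with $n_j$ resonant and
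$$\|f_j\|_{t_j}\le2^{-j}\epsilon,\qquad\operatorname{ord}f_j>j .$$

Let $\bar f_j$ be the resonant part of $f_j$. It is the average of $\vartheta^{-1}f_j(\vartheta x)$ over the group
$$\mathbb T_\kappa=\{\vartheta\in\mathbb T^2:\vartheta^\kappa=1\},$$
so its norm is at most that of $f_j$. Put $n_{j+1}=n_j+\bar f_j$. Since $\operatorname{ord}\bar f_i\ge q-1$, the Schwarz lemma gives, uniformly in $j$,
$$\|n_j\|_{t_j}\le\epsilon\sum_i2^{-i}e^{-(q-1)\sigma_i}=O(q^{-\infty}).$$
By Lemma 6.3(i), we may apply Lemma 6.1 to $n_{j+1}$ and $f_j-\bar f_j$. For $j\le N$ it gives
$$\|f_{j+1}\|_{t_{j+1}}\le Cj^{2\tau+6}\big(O(q^{-\infty})+2^{-j}\epsilon\big)\|f_j\|_{t_j}\le\tfrac12\|f_j\|_{t_j}.$$
The coordinate changes have total size $O(\epsilon)$. Take $n=n_N$, $f_*=f_N$ and $t=t_1/4$.

Finally, let $x^ae_i$ be the monomial in the statement. Since $\operatorname{ord}n\ge|a|$ and $\operatorname{ord}f_*>|a|$, the Taylor coefficients of $\Theta_*$ of degree less than $|a|$ are those given by (2.2). Compare the coefficients of $x^a$ in (6.2), apply $E_{\mu_*}^{-1}$, and take the $i$-th coordinate. The coefficient of $x^a$ in $\Theta_*$ drops out by resonance. We find that the coefficient of $x^ae_i$ in $n$ has modulus $|c_a|/|\lambda-\mu_*|$, and Lemma 6.4 applies. ∎

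The next lemma shows that near $\mu_*$ it suffices to linearize $\Lambda+n$ approximately.

**Lemma 6.6.** *Let $\delta\ge\exp(-q^{A+1})$ be negligible, and let $\mu$ be given by Lemma 6.3(ii). Let $S'\subset S$ be compact and $q^{-C}\le\sigma\le1$; both may depend on $q$. Suppose that $G:P_{S'+\sigma\mathbf 1}\to P_S$ is holomorphic, is tangent to the identity at $0$, has Jacobian $1$, and satisfies*
$$(\Lambda+n)\circ G-G\circ\Lambda=\delta\cdot O(q^{-\infty}).\tag{6.3}$$
*Then $S'\subset U(\mu)$, and $\Phi_\mu-\Phi_{\mu_0}\circ G=o(1)$ uniformly on $P_{S'}$.*

*Proof.* We have $|\mu-\mu_*|\le2\delta$ and $2^{-N}\le\delta^2$. So, after $t$ is decreased by a fixed amount, $E_\mu E_{\mu_*}^{-1}\Theta_*$ conjugates $H_\mu$ to $\Lambda+n+f$, with $\operatorname{ord}f\ge2$ and $\|f\|_t=O(\delta)$.

Write $f=f'+f''$, where $f'$ consists of the terms of degree less than $q-1$. Decreasing $t$ again, we have $\|f'\|_t=O(\delta)$ and $\|f''\|_t=\delta\cdot O(q^{-\infty})$. The monomials of $f'$ are non-resonant. As $\delta$ is negligible, they satisfy (6.1) at $\Lambda$ with constants independent of $q$.

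Apply Lemma 6.1 once, to $n+f''$ and $f'$. We obtain $\Theta=\Phi_{\mu_0}+o(1)$, with $D\Theta(0)=E_\mu$, such that
$$H_\mu\circ\Theta=\Theta\circ F,\qquad F=\Lambda+n+\delta\cdot O(q^{-\infty})\quad\text{on }P_S .$$

On $P_{S'+\frac34\sigma\mathbf 1}$ the first two derivatives of $G$ are bounded by a power of $q$. So is $DG^{-1}$, since the Jacobian is $1$. By (6.3) and the inverse function theorem,
$$F\circ G=G\circ(\Lambda+\tilde f)\quad\text{on }P_{S'+\frac12\sigma\mathbf 1},$$
where $\tilde f$ is holomorphic, $\operatorname{ord}\tilde f\ge2$ and $\tilde f=\delta\cdot O(q^{-\infty})$.

By Lemma 6.3(ii), we may apply Lemma 6.2 with Diophantine constant comparable to $\delta$ and with margin $\sigma/4$. It linearizes $\Lambda+\tilde f$ by a map $\Psi=\mathrm{id}+O(q^{-\infty})$, defined near $P_{S'}$. Then $\Phi_\mu=\Theta\circ G\circ\Psi$. ∎

### 6.5. Proof of Theorem 3.1

Use resonances of type I, with $m=k$. Let $S$ be a compact neighborhood in $U(\mu_0)$ of
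$$Q\cup\{(\log r,\log\rho'),\ (\log r,\log(\rho+\rho'))\}.$$
Here $n=(0,\beta z^m)$. The number $\delta=|\beta|r^m/\rho$ is negligible and at least $\exp(-q^{A+1})$. Choose $\mu$ by Lemma 6.3(ii), and put
$$G(z,w)=\Big(z,\ w+\frac{\beta z^m}{\lambda^m-\mu}\Big).$$
Then $(\Lambda+n)\circ G=G\circ\Lambda$, and $|\beta|r^m/|\lambda^m-\mu|\to\rho$.

Let $S'=Q\cup\{(\log r,\log\rho')\}$ and $\sigma=q^{-2}$. On $P_{S'+\sigma\mathbf 1}$ we have $G=(z,w+w_0(z/r)^m)+o(1)$ with $|w_0|=\rho$. On $P_{Q+\sigma\mathbf 1}$ we have $G=\mathrm{id}+o(1)$. So $G$ takes values in $P_S$, and Lemma 6.6 gives the theorem. ∎

### 6.6. Proof of Theorem 3.2

Use resonances of type II with $k/l\to v_2/|v_1|$. Let $\ell$ be the linear form on $\mathbb R^2$ with $\ell(v)=0$ and $\ell(\mathbf 1)=1$. Then
$$\frac{\kappa\cdot s}{q}\to\ell(s),\qquad\frac{(l,-k)}{k-l}\to-\frac v\omega .\tag{6.4}$$
Let $S$ be a compact neighborhood of $[s^0,s^1]\cup Q$ in $U(\mu_0)$. Fix $\eta>0$, small compared with $\varepsilon$ and with the size of this neighborhood, and put $T_j=q(\ell(s^0)+j\eta)$.

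Write
$$n(x)=\Lambda_*\,x\,g(u),\qquad u=x^\kappa,\qquad g=(g_1,g_2),\qquad b=kg_1+lg_2 .$$
The functions $g$ and $b$ vanish at $0$. They are holomorphic and negligible on $|u|\le e^{T_4}$, and $|g'(0)|\ge\exp(-q^A)$.

*Step 1: preservation of volume.* Put $F_*=\Lambda_*+n$ and $\mathcal J=\log(\det D\Theta_*/\det E_{\mu_*})$. By Lemma 2.2, $\mathcal J=O(1/q)$. Taking Jacobians in (6.2) gives
$$\log\frac{\det DF_*}{\lambda\mu_*}=\mathcal J-\mathcal J\circ F_*+O(2^{-N})\quad\text{on }P_S.$$

Since $F_*$ commutes with $\mathbb T_\kappa$, we may replace $\mathcal J$ by its average $\bar{\mathcal J}$ over this group. The function $\bar{\mathcal J}$ is invariant under $\Lambda_*$. It has order at least $q$, so its derivative is negligible near $P_S$. Hence the right side is $O(q^{-\infty})|g(u)|+O(2^{-N})$.

On the other hand,
$$\frac{\det DF_*}{\lambda\mu_*}=1+g_1+g_2+ub'+g_1g_2+u(kg_1'g_2+lg_2'g_1).$$
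Thus $g_1+g_2+ub'=O(q^{-\infty})|g|+O(2^{-N})$ pointwise. Together with $kg_1+lg_2=b$, this gives
$$g=g^0+O(q^{-\infty})|g^0|+O(2^{-N}),\qquad g^0:=\frac{(l,-k)\,ub'+(1,-1)\,b}{k-l}.\tag{6.5}$$

*Step 2: a circle on which $b$ behaves like a monomial.* Let $M(t)=\max_{|u|=e^t}|b(u)|$. By (6.5) and Cauchy's estimates,
$$|g'(0)|e^{t-1}\le C\big(M(t)+2^{-N}\big).$$
So $\exp(-2q^A)\le M(t)\le1$ on $[T_1,T_3]$.

The function $\log M$ is convex, and its right derivative is at least $1$ since $b(0)=0$. By the preceding bounds, this derivative is at most $q^A$ on $[T_1,T_2]$. That interval has length $\eta q$, while the logarithm of the derivative increases on it by $O(\log q)$. It therefore contains a subinterval $[t_*-\sqrt q,\ t_*+\sqrt q]$ on which the derivative lies between $J$ and $(1+o(1))J$, for some $J\in[1,q^A]$.

Set
$$L=\tanh\frac\omega2,\qquad\delta=\frac{M(t_*)}L,\qquad B=\frac b{i\delta},$$
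and choose $\mu$ by Lemma 6.3(ii). The number $\delta$ satisfies the hypotheses of Lemma 6.6. The constant $L$ is chosen so that
$$\log(1-L)=-\alpha\omega,\qquad\log(1+L)=(1-\alpha)\omega.\tag{6.6}$$

For real $\xi$ put $\tilde M(\xi)=M(t_*+\xi/J)/\delta$. Then $\tilde M(\xi)\le Le^\xi$ on $[-J\sqrt q,0]$, and $\tilde M(\xi)\le Le^{(1+o(1))\xi}$ on $[0,J\sqrt q]$. Further to the left, $\log\tilde M$ has slope at least $1/J$. Hence, for fixed $R>0$,
$$\int_{-\infty}^{-R}\tilde M\le e^{-R}+Je^{-J\sqrt q}=e^{-R}+o(1).\tag{6.7}$$

If $|u_0|=e^{t_*}$, every limit of the functions $\xi\mapsto B(u_0e^{\xi/J})$ is entire and bounded by $Le^{\operatorname{Re}\xi}$. By Liouville's theorem it is a multiple of $e^\xi$. Therefore
$$B(u_0e^{\xi/J})=B(u_0)e^\xi+o(1),\tag{6.8}$$
uniformly in $u_0$ and locally uniformly in $\xi\in\mathbb C$.

*Step 3: a differential equation.* Fix $\sigma_0>0$, small compared with $\eta$, such that $Le^{\sigma_0}<1$. Let $y$ be the solution near $0$ of
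$$uy'(u)=B\big(ue^{y(u)}\big),\qquad y(0)=0 .$$
We claim that $y$ is holomorphic on the disk $|u|<e^{t_*+\sigma_0/J}$, and that uniformly on this disk
$$y=O(1/J),\qquad Y:=1+uy'=\frac1{1-B(u)}+o(1).\tag{6.9}$$

It suffices to prove this along any sequence of rays $u=u_0e^{\xi/J}$, $\xi\le\sigma_0$, with $|u_0|=e^{t_*}$ and $B(u_0)\to\beta$. Here $|\beta|\le L$. The function $Z=Jy$ satisfies
$$\frac{dZ}{d\xi}=B\big(u_0e^{(\xi+Z)/J}\big),\qquad Z(-\infty)=0 .$$
As long as $|Z|\le1$, the right side is at most $\tilde M(\xi+1)$ in modulus. By (6.7), for large $R$ the solution exists on $(-\infty,-R]$, and there $Z$ and $dZ/d\xi$ are $O(e^{-R})+o(1)$.

On $[-R,\sigma_0]$ the equation converges, by (6.8), to $dZ/d\xi=\beta e^{\xi+Z}$. The solutions of the latter are $e^{-Z}=\mathrm{const}-\beta e^\xi$, and our initial value gives $\mathrm{const}=1+O(e^{-R})$. Since $|\beta e^\xi|\le Le^{\sigma_0}<1$, the solution exists up to $\xi=\sigma_0$. Letting $R\to\infty$, we get
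$$Z\to-\log(1-\beta e^\xi),\qquad Y=1+\frac{dZ}{d\xi}\to\frac1{1-\beta e^\xi}$$
uniformly. This proves (6.9).

*Step 4: the approximate linearization.* Define
$$h=\frac{(l,-k)\log Y+(1,-1)\,y}{k-l},\qquad G(x)=x\,e^{h(u)} .$$
Then $\kappa\cdot h=y$ and $h_1+h_2=-\log Y$. So $G$ is tangent to the identity, and its Jacobian is $e^{h_1+h_2}(1+uy')=1$. By (6.4) and (6.9),
$$G(x)=x\exp\Big(\frac v\omega\log\big(1-B(u)\big)+o(1)\Big).\tag{6.10}$$

Put $\hat u=G(x)^\kappa=ue^y$. From $Y=1+B(\hat u)$ and $u\,d\hat u/du=\hat uY$ we get $u(\log Y)'=\hat uB'(\hat u)$. Together with $uy'=B(\hat u)$, this gives
$$i\delta\,uh'(u)=g^0(\hat u).$$

Now restrict to $|u|\le e^{t_*+\sigma_0/(2J)}$. Since $h$ is bounded, Cauchy's estimates give $uh'=O(J)$ and $u(uh')'=O(J^2)$ there. In particular $g^0(\hat u)=O(\delta J)$. Using $\Lambda^\kappa=e^{i\delta'}$ and $\delta'=\delta+O(\delta^2)$, we obtain
$$G(\Lambda x)=\Lambda G(x)\big(\mathbf 1+g^0(\hat u)\big)+O(\delta^2J^2).$$
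On the other hand, by (6.5),
$$(\Lambda+n)(G(x))=\Lambda G(x)\big(\mathbf 1+g^0(\hat u)\big)+\delta\cdot O(q^{-\infty}).$$
As $\delta J^2$ is negligible, (6.3) holds.

*Step 5: conclusion.* Define $s=s^0+\alpha v+\eta'\mathbf 1$ by the condition $\kappa\cdot s=t_*$. By (6.4), $\eta/2<\eta'<3\eta$. Put
$$S'=[s^0,s]\cup Q,\qquad\sigma=\frac{\sigma_0}{2qJ}.$$
At the points $s'$ of $Q$, which include $s^0$, we have $\kappa\cdot s'\le t_*-\eta q/2$. So $|u|\le e^{t_*+\sigma_0/(2J)}$ on $P_{S'+\sigma\mathbf 1}$.

Let $x\in P_{S'+\sigma\mathbf 1}$. If $|u|\le e^{t_*-\sqrt q}$, then $B(u)=o(1)$ and $G(x)=xe^{o(1)}$. This case covers all of $P_{Q+\sigma\mathbf 1}$.

Otherwise $x\in P_{s+o(1)}$. By (6.6), the number $\omega^{-1}\log|1-B(u)|$ lies within $O(\sigma_0)$ of $[-\alpha,1-\alpha]$. In both cases, for $x\in P_{[s^0,s]+\sigma\mathbf 1}$, formula (6.10) gives
$$e^{-4\eta}G(x)\in P_{[s^0,s^1]},\qquad|G_1(x)|\ge|z|\,e^{(1-\alpha)v_1-\eta}.\tag{6.11}$$

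Thus $G$ takes values in $P_S$. By Lemma 6.6, $S'\subset U(\mu)$ and $\Phi_\mu=\Phi_{\mu_0}\circ G+o(1)$ on $P_{S'}$. This proves (i). Taking $(z',w')=e^{-4\eta}G(x)$ in (6.11) proves (ii), with an error $O(\eta)$.

For (iii), apply (6.8) with imaginary $\xi$ at a point of the circle $|u|=e^{t_*}$ where $|B|=L$. We find $u_1$ on this circle with $B(u_1)=-L+o(1)$. Any $\vartheta\in\mathbb T^2$ is within $O(1/q)$ of a point $\vartheta'$ with $(\vartheta'e^s)^\kappa=u_1$. By (6.6) and (6.10),
$$G(\vartheta'e^s)=\vartheta'e^{s+(1-\alpha)v}+o(1)=\vartheta e^{s^1}+O(\eta).$$
Since $\eta$ is small compared with $\varepsilon$, the theorem follows. ∎
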